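# VC density equals dp-rank in stable theories

Claude

*Autonomous unpublished manuscript*

**Abstract.** Aschenbrenner, Dolich, Haskell, Macpherson and Starchenko proved that $\mathrm{vc}^T(m)\le m\,\mathrm U(T)$ when $T$ has finite U-rank and does not have the finite cover property. We determine the VC density function of every stable theory: $\mathrm{vc}^T(m)=m\,\mathrm{dp}(T)$. More generally, in a stable theory the VC density of a partial type equals its dp-rank.

## 1. Introduction

Let $T$ be a complete theory and $\pi(x)$ a partial type in a finite tuple of variables. For a formula $\varphi(x;y)$ and a finite nonempty set $B$ of parameter tuples, let $S^\pi_\varphi(B)$ be the set of complete $\varphi$-types over $B$ consistent with $\pi$. Put
$$\mathrm{vc}(\pi)=\sup_\varphi\ \inf\{r\ge 0: |S^\pi_\varphi(B)|=O(|B|^r)\}.$$
When $\pi$ is $x=x$ with $|x|=m$, this is the value $\mathrm{vc}^T(m)$ of [2, 3]. Equivalently, it is the supremum of the VC densities of formulas with $m$ parameter variables.

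An *ict-pattern of depth $k$* in $\pi$ consists of formulas $\varphi_i(x;y_i)$ and parameters $b_{ij}$, for $i<k$ and $j<\omega$, such that for every $\eta:k\to\omega$ some $a\models\pi$ satisfies $\varphi_i(a;b_{ij})\Leftrightarrow j=\eta(i)$. The *dp-rank* $\mathrm{dp}(\pi)\in\mathbb N\cup\{\infty\}$ is the supremum of these depths. We write $\mathrm{dp}(T)$ for the dp-rank of $x=x$ in one variable.

### Previous results

The inequality $\mathrm{dp}(\pi)\le\mathrm{vc}(\pi)$ always holds. The following upper bounds were known.

* The main theorem of [3] gives $|S_\varphi(B)|=O(|B|^{|x|\,\mathrm U(T)})$ if $T$ has finite U-rank and does not have the finite cover property. Bhaskar's identification of thicket density with Shelah's local $\omega$-rank [5] makes the second hypothesis unnecessary. The exponent can be far from optimal: $(\mathbb Z/p^d\mathbb Z)^{(\omega)}$ has U-rank $d$ and $\mathrm{vc}^T(1)=1$.
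* Halevi and Palacín [13, Theorem 3.7] proved that VC density equals dp-rank in one-based groups, extending the results of [3] on modules.
* Guingona and Hill [12] proved the equality in all theories when $B$ ranges only over indiscernible sequences.
* Almost linear neighborhood complexity is known for monadically stable graph classes [9] and for monadically dependent graph classes [10]. These monadic hypotheses are stronger than dp-minimality.

Whether VC density is bounded by any function of dp-rank is a problem raised in various forms in [2, 12, 17], and it is listed as open by Chernikov and Jiang [7]. An early preprint [16] announced $\mathrm{vc}\le\mathrm{dp}+1$. However, the proof of its Theorem 4.2 treats a set system as a maximum class on the basis of its cardinality alone, without bounding its VC dimension.

### Results

We solve the problem for all stable theories, with the optimal bound.

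**Theorem 1.1.** *Let $T$ be stable and let $\pi(x)$ be a partial type with $\mathrm{dp}(\pi)\le w<\infty$. For every formula $\varphi(x;y)$ and every $\varepsilon>0$ there is $K$ such that*
$$|S^\pi_\varphi(B)|\le K|B|^{w+\varepsilon}$$
*for all finite nonempty $B$.*

**Corollary 1.2.** *If $T$ is stable, then $\mathrm{vc}(\pi)=\mathrm{dp}(\pi)$ for every partial type $\pi$, and*
$$\mathrm{vc}^T(m)=m\,\mathrm{dp}(T)\qquad(m\ge1).$$

*Proof.* If $\mathrm{dp}(\pi)\ge k$, then for some formula the realizations of $\pi$ cut out all $k$-element subsets of an infinite set [17, §2]. Hence $\mathrm{vc}(\pi)\ge k$. Theorem 1.1 gives the reverse inequality.

The dp-rank of $x=x$ in $m$ variables is at most $m\,\mathrm{dp}(T)$ by subadditivity [17, Theorem 4.8]. It is at least $m\,\mathrm{dp}(T)$, because patterns in different coordinates can be combined. ∎

In a stable theory dp-rank is the supremum of the weights of types [1], so $\mathrm{dp}(T)\le \mathrm U(T)$ when the latter is finite. Corollary 1.2 therefore replaces the density bound of [3] by the exact value and replaces both of its hypotheses by stability.

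It also shows that, for stable $T$:

* $\mathrm{vc}^T(1)$ is an integer or $\infty$;
* $\mathrm{vc}^T(m)=m\,\mathrm{vc}^T(1)$;
* $T$ is dp-minimal if and only if $\mathrm{vc}^T(1)=1$.

This answers, for stable theories, the questions in [2, §3.2] and [3, §2.5]. We make no claim about unstable theories.

**Remark 1.3.** The $\varepsilon$ in Theorem 1.1 cannot be removed. For each $k\geq 3$, take a finite $k$-regular graph $G_k$ of girth greater than $k$ and subdivide each edge once. The disjoint union of these graphs is superflat, hence stable [19] and dp-minimal [6]. Yet at least $k|B|/2$ adjacency types are realized over $B=V(G_k)$.

### Outline

Dp-rank bounds the size of an independent family of tuples that all fork with a realization of $\pi$. The main step, Proposition 5.1, gives the same bound with independence replaced by a mixing condition, defined using pseudofinite dimension. It rests on a rigidity property of domination in finite dp-rank, Proposition 3.4. Section 6 deduces the theorem by induction on a local rank.

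Several tools come from elsewhere. Lemma 3.2 is Hyttinen's weight-one decomposition [15], reproved in the form we need. Coarse pseudofinite dimension is taken from Hrushovski [14], and it was combined with local stability in [8]. The resampling in Lemma 4.3 is modelled on dependent random choice [11].

## 2. Conventions

Fix $T,\pi,w,\varphi$ as in Theorem 1.1, and name the parameters of $\pi$.

We may assume that the language is countable. Indeed, by compactness, for each $(w+1)$-tuple of formulas some finite part of $\pi$ admits no ict-pattern with those formulas. Closing off gives a countable sublanguage containing $\varphi$ in which the restriction of $\pi$ has dp-rank at most $w$. It suffices to prove the theorem for this reduct. We also pass to $T^{\mathrm{eq}}$. Thus **$T=T^{\mathrm{eq}}$ is stable, its language $L$ is countable, and $\pi$ is over $\emptyset$.**

We use the forking calculus, canonical bases, and stationarity over algebraically closed sets, as in [18, Chapter 1]. We write $u\downarrow_C v$ for forking independence and otherwise say that $u$ *forks with* $v$ over $C$. To *move* a tuple over $C$ is to replace it by a conjugate over $C$.

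We record three standard facts.

**(S1)** If $a\models\pi$, and $f_1,\dots,f_k$ are independent over $C$ and each forks with $a$ over $C$, then $k\le w$. See [1] or [13, §3.1].

**(S2)** If $C\subseteq D$, $u\downarrow_C D$, and $u$ forks with $v$ over $C$, then $u$ forks with $v$ over $D$.

**(S3)** For algebraically closed $C$, let $\mathfrak p_{u/C}$ be the global nonforking extension of $\mathrm{tp}(u/C)$. It is definable over $C$. For a partitioned formula $\psi$, let $R_\psi(u/C)\in\mathbb N$ be the Cantor–Bendixson rank of $\mathfrak p_{u/C}|\psi$ in the space of global $\psi$-types. If $C\subseteq D$ are algebraically closed, then
$$R_\psi(u/D)\le R_\psi(u/C),$$
with equality exactly when $\mathfrak p_{u/D}|\psi=\mathfrak p_{u/C}|\psi$.

For a tuple $\bar b=(b_1,\dots,b_n)$, we write $\bar b_{-i}$ for the tuple with $b_i$ omitted.

## 3. Domination in finite dp-rank

Say that $u$ *dominates* $v$ over $C$ if $z\downarrow_C u$ implies $z\downarrow_C v$ for all $z$.

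Say that $e\notin\mathrm{acl}(C)$ has *weight one* over $C$ if, whenever $C\subseteq D$ and $e\downarrow_C D$, any two tuples that fork with $e$ over $D$ fork with each other over $D$. This property passes to nonforking extensions.

**Lemma 3.1.** *Work over $C$.*

1. *If $e$ has weight one and forks with $u$, then $u$ dominates $e$.*
2. *If $u_1,\dots,u_n$ are independent and $u_i$ dominates $v_i$ for each $i$, then $v_1,\dots,v_n$ are independent.*

*Proof.* The first statement is immediate from the definitions. For the second, replace $u_i$ by $v_i$ one index at a time. ∎

**Lemma 3.2.** *Let $a\models\pi$ and let $C$ be a set. There are $C'\supseteq C$ with $a\downarrow_C C'$ and finite tuples $e_1,\dots,e_r$ such that, over $C'$, the $e_i$ are independent, each has weight one and forks with $a$, and $\bar e$ dominates $a$.*

*Proof.* By (S1), choose $r$ maximal such that there are $C'\supseteq C$ with $a\downarrow_C C'$ and finite tuples $e_1,\dots,e_r$, independent over $C'$ and each forking with $a$ over $C'$. For any such choice, maximality implies that $\bar e$ dominates $a$ over $C'$. It remains to arrange weight one, which we do for one index $i$ at a time.

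Starting from $C_0=C'$, put $C_{\alpha+1}=C_\alpha X$ whenever there is a tuple $X$ such that
$$X\downarrow_{C_\alpha}a,\qquad X\downarrow_{C_\alpha e_i}a\bar e,\qquad X\text{ forks with }e_i\text{ over }C_\alpha. \tag{3.1}$$
Take unions at limits. By local character the process stops, at some $C''$.

By transitivity, $a\downarrow_{C'}C''$ and $C''\downarrow_{C'e_i}a\bar e$. Hence $\bar e_{-i}\downarrow_{C'}C''e_i$. So the $e_j$ remain independent over $C''$, and those with $j\ne i$ that had weight one still do. They all still fork with $a$, by (S2).

Suppose $e_i$ does not have weight one over $C''$. Take $D\supseteq C''$ with $e_i\downarrow_{C''}D$, and finite tuples $u\downarrow_D v$ that both fork with $e_i$ over $D$. Move $Duv$ over $C''e_i$ so that $Duv\downarrow_{C''e_i}a\bar e$. Then $D\downarrow_{C''}a\bar e$, and $u$, $v$ and the $e_j$ with $j\ne i$ are independent over $D$.

Over $C''$, the tuple $X=Du$ satisfies the last two conditions of (3.1), so it fails the first. Since $D\downarrow_{C''}a$, it follows that $u$ forks with $a$ over $D$. The same holds for $v$, and it holds for each $e_j$ by (S2). This contradicts the maximality of $r$.

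Replace $C'$ by $C''$ and proceed to the next index. ∎

The next lemma uses finite dp-rank essentially, because it applies (S1) to a forking extension of the type of $a$.

**Lemma 3.3.** *Let $C\subseteq E$ be algebraically closed. Suppose that, over $C$, the tuple $e$ has weight one, forks with $E$, and forks with some realization of $\pi$. Then every $e'\equiv_E e$ forks with $e$ over $C$.*

*Proof.* Let $(u_i)_{i\ge1}$ be a Morley sequence of $\mathrm{tp}(e/E)$. It suffices to show that $u_1$ forks with $u_2$ over $C$. For then a realization $e''\equiv_E e$ with $e''\downarrow_E ee'$ forks with both $e$ and $e'$ over $C$, and we can apply weight one of $e''$.

Suppose instead that $u_1\downarrow_C u_2$. The whole sequence is not independent over $C$, because $\mathrm{tp}(e/E)$ forks over $C$. Let $k\ge2$ be maximal such that $u_1,\dots,u_k$ are independent over $C$.

Add $u_1,\dots,u_{k-2}$ to both $C$ and $E$, take algebraic closures, and renumber the remaining terms. The new type $p=\mathrm{tp}(u_1/C)$ is a nonforking extension of the old one, so the hypotheses still hold for $u_1$, by (S2). By total indiscernibility, $u_1,u_2,u_3$ are now pairwise independent, but not independent, over $C$. We suppress $C$ from now on.

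*Long circuits.* Call a finite sequence of realizations of $p$ a *circuit* if it is not independent but all its proper subsequences are. We have a circuit of length three.

Given a circuit $(v_1,\dots,v_n)$, choose $v,v'$ such that $(v_n,v,v')$ is a circuit and $vv'\downarrow_{v_n}v_1\dots v_{n-1}$. Then $(v_1,\dots,v_{n-1},v,v')$ is a circuit:

* It is not independent, since $v_n$ has weight one and forks with both $v_1\dots v_{n-1}$ and $vv'$.
* Omitting $v'$ leaves an independent sequence, since $v\downarrow v_1\dots v_n$. The same holds when $v$ is omitted.
* For $i<n$, the element $v_n$ is independent from $(v_j)_{j<n,\,j\ne i}$, and hence so is $vv'$. Since $v\downarrow v'$, omitting $v_i$ leaves an independent sequence.

*Attaching witnesses.* Take a circuit $(v_0,\dots,v_n)$ with $n>w$. Choose $X_0=a\models\pi$ forking with $v_0$. For $i\ge1$, choose $X_i$ with $v_iX_i\equiv u_1E$. Make these choices successively so that $X_i\downarrow_{v_i}\bar vX_0\dots X_{i-1}$. The $X_i$ are then independent over $\bar v$, and so
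$$X_i\downarrow_{v_i}(v_jX_j)_{j\ne i}. \tag{3.2}$$
Replacing $v_j$ by $v_jX_j$ one index at a time, we deduce that
$$\text{every proper subfamily of }(v_jX_j)_{0\le j\le n}\text{ is independent.} \tag{3.3}$$

On the other hand, $X_i$ dominates $v_i$, so $X_0,\dots,X_n$ are not independent, by Lemma 3.1. Therefore $a$ forks with $F=X_1\dots X_n$.

By (3.3), $v_1,\dots,v_n$ are independent over $F$. By (S1), one of them, say $v_1$, satisfies $a\downarrow_F v_1$. Put $F'=X_2\dots X_n$. By (3.2), we also have $a\downarrow_{F'v_1}X_1$. Hence
$$\kappa:=\mathrm{Cb}(a/\mathrm{acl}(Fv_1))\subseteq\mathrm{acl}(F)\cap\mathrm{acl}(F'v_1).$$

Choose $v\equiv_{\mathrm{acl}(F)}v_1$ with $v\downarrow_F v_1$. Then $\kappa\subseteq\mathrm{acl}(F'v)$ as well. Since $v_1\downarrow_{X_1}F'$, the pair $(v_1,v)$ begins a Morley sequence over $X_1$, and $v_1v\downarrow_{X_1}F'$. The first fact gives $v_1\downarrow v$. The second, together with $X_1\downarrow F'$, gives $v_1v\downarrow F'$.

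Thus $v_1\downarrow_{F'}v$, so $\kappa\subseteq\mathrm{acl}(F')$ and $a\downarrow_{F'}F$. But $a\downarrow F'$ by (3.3). Therefore $a\downarrow F$, a contradiction. ∎

**Proposition 3.4.** *Let $a\models\pi$, let $C\subseteq E$ be algebraically closed, and suppose that $E$ dominates $a$ over $C$. Then every $a'\equiv_E a$ dominates $a$ over $C$.*

*Proof.* Let $z\downarrow_C a'$. Take $C'$ and $\bar e$ from Lemma 3.2, with $C'$ algebraically closed. Moving them over $Ca$, we may assume that $C'\downarrow_C Eaa'z$. Put $E'=\mathrm{acl}(EC')$. Then $z\downarrow_{C'}a'$, and $a\equiv_{E'}a'$ by stationarity.

Moreover, $E'$ dominates $a$ over $C'$. Indeed, $u\downarrow_{C'}E'$ implies $uC'\downarrow_C E$, hence $uC'\downarrow_C a$, hence $u\downarrow_{C'}a$. In particular, each $e_i$ forks with $E'$ over $C'$.

Choose $\bar e'$ with $a'\bar e'\equiv_{E'}a\bar e$. Then choose $\bar e''\equiv_{\mathrm{acl}(C'a')}\bar e'$ with $\bar e''\downarrow_{C'a'}z$. By Lemma 3.3, applied with $E'$ and with $\mathrm{acl}(C'a')$, the tuple $e_i'$ forks over $C'$ with both $e_i$ and $e_i''$. So, over $C'$, $e_i''$ dominates $e_i'$, which dominates $e_i$.

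The family $z,e_1'',\dots,e_r''$ is independent over $C'$. By Lemma 3.1, so is $z,e_1,\dots,e_r$. Since $\bar e$ dominates $a$, we get $z\downarrow_{C'}a$, and therefore $z\downarrow_C a$. ∎

## 4. Coarse dimension and tight bases

Suppose that Theorem 1.1 fails for $\varphi$ and some $\varepsilon>0$. Then, in some model $M$ of $T$, there are finite sets $B_\nu$ and $A_\nu\subseteq\pi(M)$ with
$$t_\nu:=|B_\nu|\to\infty,\qquad |A_\nu|=\lceil t_\nu^{w+\varepsilon}\rceil,$$
such that distinct members of $A_\nu$ have distinct $\varphi$-types over $B_\nu$.

For each $\nu$, expand $M$ by predicates $A,B$ for these sets. For each formula $\theta(u;v)$ and positive rational $\alpha$, add a predicate for
$$\{c:|\theta(M;c)|\le t_\nu^\alpha\}.$$
Iterate this $\omega$ times to obtain a countable language $L^+$. Let $\mathbb M$ be a monster model of the theory of a nonprincipal ultraproduct of these expansions, chosen so that its $L$-reduct is also a monster model.

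**Forking, domination, $\mathrm{acl}$, $\equiv$, $\mathfrak p_{u/C}$ and $R_\psi$ continue to refer to $L$.** We write $\equiv^+$ for equality of $L^+$-types, and $\mathrm{cl}$ for $L^+$-algebraic closure in the sorts of $L$. A *closed set* is a countable set $C$ with $\mathrm{cl}(C)=C$. Closed sets are algebraically closed in $L$.

For a nonempty $L^+$-definable set $X=\theta(\mathbb M;c)$, let $\delta(X)\in[0,\infty]$ be the infimum of the $\alpha$ for which $c$ satisfies the predicate above. In the ultraproduct, this is the ultralimit of $\log|X_\nu|/\log t_\nu$. Thus
$$\delta(B)=1,\qquad\delta(A)=w+\varepsilon.$$
For a finite tuple $u$ and a countable set $C$, let $\delta(u/C)$ be the infimum of $\delta(X)$ over the $L^+(C)$-definable sets containing $u$.

The added predicates make $\delta$ continuous in the sense of [14, §2]; see also [4, §2]. It therefore has the following standard properties.

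**(D1)** $\delta(u/C)$ is invariant under $L^+$-automorphisms and is the infimum of $\delta(u/C_0)$ over finite $C_0\subseteq C$.

**(D2)** $\delta(uv/C)=\delta(u/C)+\delta(v/Cu)$. Finite sets have dimension $0$, and $\delta(u/\mathrm{cl}(C))=\delta(u/C)$.

**(D3)** Every nonempty $L^+(C)$-definable set $X$ contains some $u$ with $\delta(u/C)=\delta(X)$. Every type $\mathrm{tp}^+(u/C)$ has a global extension containing no formula of dimension less than $\delta(u/C)$.

We only take dimensions of finite tuples from $A$ and $B$, so all dimensions below are finite.

The next lemma gives independence in both senses at once.

**Lemma 4.1.** *Let $C$ be closed, let $D\supseteq C$ be countable, and let $U$ be a countable tuple with a finite, possibly empty, subtuple $u$. There is $U'\equiv^+_C U$ with $U'\downarrow_C D$ and $\delta(u'/D)=\delta(u/C)$.*

*Proof.* Let $\Omega_0$ be the set of global extensions of $\mathrm{tp}^+(U/C)$ containing no formula in the variables of $u$ of dimension less than $\delta(u/C)$. It is nonempty, compact, and invariant under $L^+$-automorphisms over $C$.

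Enumerate as $\psi_0,\psi_1,\dots$ the partitioned $L$-formulas whose object variables are among those of $U$. The image of $\Omega_k$ in the space of global $\psi_k$-types is compact and nonempty. By stability, it has a nonempty finite set of points of maximal Cantor–Bendixson rank. Let $\Omega_{k+1}\subseteq\Omega_k$ be the preimage of this set. It is again nonempty, compact and invariant.

Take $q\in\bigcap_k\Omega_k$. Each $q|\psi_k$ has finitely many conjugates under $L^+$-automorphisms over $C$, so its canonical parameter lies in $\mathrm{cl}(C)=C$. Hence the $L$-reduct of $q$ does not fork over $C$. Let $U'$ realize $q|D$. ∎

For $C\subseteq D$, put $I(u;D/C)=\delta(u/C)-\delta(u/D)$. By (D2),
$$I(uv;D/C)=I(u;D/C)+\bigl[\delta(v/Cu)-\delta(v/Du)\bigr]. \tag{4.1}$$
The bracket is nonnegative, so $I$ is monotone in the tuple.

For $\bar b\in B^n$, define the *loss*
$$\lambda(\bar b;D/C)=\sum_{i=1}^n\bigl[\delta(b_i/C\bar b_{-i})-\delta(b_i/D\bar b_{-i})\bigr]
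=\sum_{i=1}^n\bigl[I(\bar b;D/C)-I(\bar b_{-i};D/C)\bigr].$$
Each summand is nonnegative, and $\lambda(\bar b;D/C)\le nI(\bar b;D/C)$. The loss is additive in towers of bases and continuous under countable increasing unions.

**Definition.** A closed set $C$ is *tight for* $\bar b$ if the following holds. For every $\eta>0$ and every finite set $\Psi$ of $L$-formulas $\psi(y;z)$, there is $\gamma>0$ such that every closed $D\supseteq C$ with $\lambda(\bar b;D/C)<\gamma$ satisfies
$$I(\bar b;D/C)<\eta,\qquad \mathfrak p_{b_i/D}|\psi=\mathfrak p_{b_i/C}|\psi\quad(i\le n,\ \psi\in\Psi).$$

**Lemma 4.2.**

1. *For every closed $C$, every $\bar b\in B^n$ and every $\beta>0$, there is a closed $C'\supseteq C$, tight for $\bar b$, with $\lambda(\bar b;C'/C)<\beta$.*
2. *If $C$ is tight for $\bar b$, then it is tight for every subtuple of $\bar b$, with the same choices of $\gamma$.*

*Proof.* (1) Enumerate the formulas $\psi(y;z)$ as $\psi_1,\psi_2,\dots$, and put
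$$\Phi_k(D)=\delta(\bar b/D)+\sum_{i\le n,\ j\le k}R_{\psi_j}(b_i/D).$$
Each summand is nonnegative and nonincreasing in $D$.

Start with $C_1=C$ and $\beta_1=\beta/2$. Among the closed $D\supseteq C_k$ with $\lambda(\bar b;D/C_k)<\beta_k$, choose $C_{k+1}$ so that $\Phi_k(C_{k+1})$ exceeds the infimum of $\Phi_k(D)$ by less than $1/k$. Put
$$\lambda_k=\lambda(\bar b;C_{k+1}/C_k),\qquad \beta_{k+1}=(\beta_k-\lambda_k)/2>0,$$
and let $C'=\bigcup_kC_k$. Since $\lambda_j+\beta_{j+1}\le\beta_j$, we have $\lambda(\bar b;C'/C_k)\le\beta_k$ for all $k$. In particular, $\lambda(\bar b;C'/C)<\beta$.

If $D\supseteq C'$ is closed and $\lambda(\bar b;D/C')<\beta_{k+1}$, then
$$\lambda(\bar b;D/C_k)<\lambda_k+2\beta_{k+1}=\beta_k.$$
Thus $\Phi_k(C')-\Phi_k(D)\le\Phi_k(C_{k+1})-\Phi_k(D)<1/k$. So $I(\bar b;D/C')<1/k$, and none of the integer ranks in $\Phi_k$ drops from $C'$ to $D$. By (S3), $C'$ is tight.

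(2) Let $\bar c$ be a subtuple and let $D\supseteq C$ be closed. By Lemma 4.1, we can move $D$ by an $L^+$-automorphism over $C\bar c$ so that $\delta(\bar b/D\bar c)=\delta(\bar b/C\bar c)$. This affects neither the hypothesis nor the conclusion of tightness for $\bar c$.

Now $I(\bar b;D/C)=I(\bar c;D/C)$ by (4.1). Monotonicity of $I$ gives $\lambda(\bar b;D/C)\le\lambda(\bar c;D/C)$, so tightness for $\bar b$ applies. ∎

Call $\bar c,\bar c'\in B^n$ *adjacent over $C$* if $\bar c\equiv^+_{\mathrm{cl}(C\bar c_{-i})}\bar c'$ for some $i$. This forces $\bar c_{-i}=\bar c'_{-i}$. Adjacency is symmetric and invariant under $L^+$-automorphisms over $C$. A *path* is a finite sequence whose consecutive terms are adjacent.

**Lemma 4.3.** *Let $C$ be tight for $\bar b\in B^n$, where $n\ge1$, and let $\eta>0$. There are a closed $D\supseteq C$ and a path $\bar b=\bar b^0,\dots,\bar b^N$ over $C$ such that*
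$$I(\bar b^k;D/C)<\eta\quad(0\le k\le N),\qquad \bar b^0\downarrow_D\mathrm{cl}(D\bar b^N).$$

*Proof.* Let $\mathcal O$ be the set of tuples joined to $\bar b$ by a path. The $L^+$-automorphisms over $C$ that preserve $\mathcal O$ act transitively on it. Hence
$$\iota:=\inf_{\bar c,\bar d\in\mathcal O}I(\bar c;C\bar d/C)=\inf_{\bar d\in\mathcal O}I(\bar b;C\bar d/C).$$
Let $\gamma$ witness tightness for $\eta/2$ and $\Psi=\emptyset$. Choose $\bar d\in\mathcal O$ so that $D=\mathrm{cl}(C\bar d)$ satisfies $I(\bar b;D/C)<\iota+\gamma/n$.

For each $i$, Lemma 4.1 gives $\bar c\equiv^+_{\mathrm{cl}(C\bar b_{-i})}\bar b$ with $\delta(c_i/D\bar b_{-i})=\delta(c_i/C\bar b_{-i})$. Then $\bar c\in\mathcal O$, and (4.1) gives
$$I(\bar b_{-i};D/C)=I(\bar c;D/C)\ge\iota.$$
Consequently $\lambda(\bar b;D/C)<\gamma$, and so $I(\bar b;D/C)<\eta/2$.

Apply Lemma 4.1 to $\mathrm{cl}(D\bar b)$ to obtain $\bar b'\equiv^+_D\bar b$ with
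$$\mathrm{cl}(D\bar b')\downarrow_D\bar b,\qquad\delta(\bar b'/D\bar b)=\delta(\bar b/D).$$
Both $\bar b$ and $\bar b'$ are joined to $\bar d$, so there is a path $P$ from $\bar b$ to $\bar b'$. Moreover,
$$I(\bar b\bar b';D/C)\le2\delta(\bar b/C)-2\delta(\bar b/D)<\eta.$$

Finally, move $P$ by an $L^+$-automorphism over $\mathrm{cl}(C\bar b\bar b')$ so that $\delta(P/D\bar b\bar b')=\delta(P/C\bar b\bar b')$. It remains a path from $\bar b$ to $\bar b'$, and (4.1) gives $I(P;D/C)<\eta$. The same bound holds for each term of $P$. ∎

## 5. The weight bound over a tight base

In this section $a$ is any realization of $\pi$, not necessarily in $A$. We will only need the case $m=0$ of the next proposition, but the tuples $f_l$ are needed for the induction.

**Proposition 5.1.** *Let $C$ be tight for $\bar b\in B^n$. Let $f_1,\dots,f_m$ be finite tuples such that $\mathrm{cl}(C\bar b),f_1,\dots,f_m$ are independent over $C$. If $a\models\pi$ and every $b_j$ and every $f_l$ forks with $a$ over $C$, then $n+m\le w$.*

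*Proof.* We use induction on $n$, for all $m$ simultaneously. The case $n=0$ is (S1). Suppose that $n\ge1$ and $n+m>w$. By induction, there is no configuration as in the statement with $(n-1,m+1)$ in place of $(n,m)$.

**Step 1: omitting a coordinate leaves a dominating set.** Put
$$G=\mathrm{cl}(C\bar b),\qquad E_i=\mathrm{cl}(C\bar b_{-i}),\qquad F_i=\mathrm{acl}(E_i\bar f).$$
Each $F_i$ dominates $a$ over $C$. Otherwise some finite $f_0$ with $f_0\downarrow_C F_i$ forks with $a$ over $C$. Then $E_i,f_0,\dots,f_m$ are independent over $C$, and $C$ is tight for $\bar b_{-i}$ by Lemma 4.2. This contradicts the induction hypothesis.

**Step 2: finitely many formulas witness forking.** Write $x\sim x'$ if, for some $i$, there is a tuple $Z$ with
$$xZ\equiv_C x'Z\equiv_C aF_i.$$
This relation is symmetric and type-definable in $L$ over $C$, and $a\sim a$. Step 1 and Proposition 3.4 give:
$$\text{if }a^*\sim a,\text{ then }a^*\models\pi\text{ and every }b_j\text{ and }f_l\text{ forks with }a^*\text{ over }C. \tag{5.1}$$

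Forking of $b_j$ with $a^*$ is witnessed by a formula over $Ca^*$ that holds of $b_j$ and is not in $\mathfrak p_{b_j/C}$. For a fixed formula and fixed parameters from $C$, this is an $L(Cb_j)$-definable condition on $a^*$, by (S3). Compactness therefore gives a finite set $\Psi$ such that:
$$\begin{gathered}\text{for every }a^*\sim a\text{ and }j\le n,\text{ there are }\psi\in\Psi\text{ and a tuple }c\text{ from }Ca^*\\ \text{with }\models\psi(b_j;c)\text{ and }\psi(y;c)\notin\mathfrak p_{b_j/C}.\end{gathered} \tag{5.2}$$

Let $\gamma$ witness tightness of $C$ for $\bar b$, and hence for its subtuples, for this $\Psi$ and $\eta=1$.

**Step 3: transporting $a$ along a path.** Apply Lemma 4.3 with $\eta=\gamma/(2n)$ to obtain $D$ and $\bar b^0,\dots,\bar b^N$. Put $W=\mathrm{cl}(D\bar b^0\dots\bar b^N)$.

Move $a\bar f$, together with the $F_i$, by an $L$-automorphism over $G$ so that $\bar f\downarrow_G W$. This preserves the hypotheses, the relation $\sim$, and (5.1)–(5.2). Now
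$$\bar f\downarrow_C W. \tag{5.3}$$

We construct $L$-automorphisms $\rho_k$ over $C\bar f$ such that $\rho_k$ agrees on $G$ with an $L^+$-automorphism taking $\bar b$ to $\bar b^k$. With $a_k=\rho_k(a)$, we will have $a_k\sim a_{k+1}$.

Let $\rho_0$ be the identity. Given $\rho_k$, choose $i$ and an $L^+$-automorphism $\sigma$ that takes $\bar b^k$ to $\bar b^{k+1}$ and fixes
$$E=\mathrm{cl}(C\bar b^k_{-i})=\rho_k(E_i)$$
pointwise. The tuples $\rho_k(G)$ and $\sigma\rho_k(G)$ have the same type over $E$, and both lie in $W$. By (5.3), both are independent over $E$ from
$$F=\mathrm{acl}(E\bar f)=\rho_k(F_i).$$
By stationarity, some $L$-automorphism $\tau$ fixes $F$ pointwise and agrees with $\sigma$ on $\rho_k(G)$. Put $\rho_{k+1}=\tau\rho_k$. Then $Z=F$ witnesses $a_k\sim a_{k+1}$.

Applying $\rho_k$ shows that (5.1) and (5.2) hold with $(a_k,\bar b^k)$ in place of $(a,\bar b)$.

**Step 4: domination persists over $D$.** We claim that
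$$\text{if }a^*\sim a_k,\text{ then }\mathrm{cl}(D\bar b^k)\,\bar f\text{ dominates }a^*\text{ over }D. \tag{5.4}$$

Put $H=\mathrm{cl}(D\bar b^k)$. If the claim fails, some finite $f_0$ with $f_0\downarrow_D H\bar f$ forks with $a^*$ over $D$. By (5.3), the family $H,f_0,\dots,f_m$ is independent over $D$.

Let $\bar c=\bar b^k_{-1}$. By the choice of $\eta$, we have $\lambda(\bar c;D/C)<\gamma/2$. By Lemma 4.2, choose $D'\supseteq D$ tight for $\bar c$ with $\lambda(\bar c;D'/D)<\gamma/2$. By Lemma 4.1, move $D'$ by an $L^+$-automorphism over $H$ so that
$$\mathrm{cl}(HD')\downarrow_H f_0\bar f.$$
Then $\mathrm{cl}(D'\bar c),f_0,\dots,f_m$ are independent over $D$, and hence over $D'$. Each of $f_0,\dots,f_m$ forks with $a^*$ over $D'$, by (5.1), (5.3) and (S2).

We also have $\lambda(\bar c;D'/C)<\gamma$ and $\bar c\equiv^+_C\bar b_{-1}$. The choice of $\gamma$ gives
$$\mathfrak p_{b^k_j/D'}|\psi=\mathfrak p_{b^k_j/C}|\psi\qquad(2\le j\le n,\ \psi\in\Psi).$$
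By (5.2), each entry of $\bar c$ therefore forks with $a^*$ over $D'$. This is a configuration with parameters $(n-1,m+1)$, which is impossible. So (5.4) holds.

**Step 5: propagating forking.** We show by induction on $k$ that $b_1$ forks with $a_k$ over $D$. For $k=0$ this follows from (5.2), since $a\sim a$ and $\lambda(\bar b;D/C)<\gamma$.

Suppose that $b_1$ forks with $a_k$ over $D$, but $b_1\downarrow_D a_{k+1}$. Choose
$$b^*a^*\equiv_{Da_{k+1}}b_1a_k\quad\text{with}\quad b^*\downarrow_{Da_{k+1}}W\bar f.$$
Then $a^*\sim a_{k+1}$, and $b^*$ forks with $a^*$ over $D$. By transitivity, $b^*\downarrow_D W\bar f$. This contradicts (5.4).

Thus $b_1$ forks with $a_N$ over $D$. But $b_1\downarrow_D\mathrm{cl}(D\bar b^N)$ by Lemma 4.3, so (5.3) gives
$$b_1\downarrow_D\mathrm{cl}(D\bar b^N)\,\bar f.$$
This contradicts (5.4) with $a^*=a_N$. ∎

## 6. Proof of Theorem 1.1

Let $C_0=\mathrm{cl}(\emptyset)$. By (D3), fix $a\in A$ with $\delta(a/C_0)=w+\varepsilon$. By Łoś's theorem, $a\models\pi$, and distinct elements of $A$ have distinct $\varphi$-types over $B$.

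For closed $C$, let $d_C(y)$ be an $L(C)$-formula defining $\mathfrak p_{a/C}|\varphi$. Define the set of exceptional parameters
$$N(C)=\{b\in B:\ \varphi(a;b)\text{ and }d_C(b)\text{ have different truth values}\}.$$
It is $L^+$-definable over $Ca$, and each of its elements forks with $a$ over $C$. Put $s(C)=\delta(N(C))$, with $s(C)=0$ if $N(C)$ is empty. Thus $0\le s(C)\le1$.

**Lemma 6.1.** *Let $C\subseteq D$ be closed. If $b\in B$ and $\delta(b/D)>s(C)$, then $b\in N(C)$ if and only if $b\in N(D)$. Moreover, $s(D)\le s(C)$.*

*Proof.* By Lemma 4.1, choose $b'\equiv^+_D b$ with $b'\downarrow_D a$ and $\delta(b'/Da)=\delta(b/D)$. The first condition gives $b'\notin N(D)$, and the second gives $b'\notin N(C)$. Hence $d_C(b')\leftrightarrow d_D(b')$. Since $b'\equiv_D b$, the same equivalence holds for $b$. This proves the first assertion.

If $s(D)>s(C)$, choose $b\in N(D)$ with $\delta(b/Da)=s(D)$. The first assertion gives $b\in N(C)$. Then $\delta(b/Da)\le s(C)$, a contradiction. ∎

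**Lemma 6.2.** *Let $C$ be closed and $\bar b\in N(C)^n$. If $\delta(b_i/C\bar b_{-i})>s(C)$ for every $i$, then $n\le w$.*

*Proof.* By Lemma 4.2, choose $D\supseteq C$ tight for $\bar b$, with loss so small that $\delta(b_i/D\bar b_{-i})>s(C)$ for every $i$. By Lemma 6.1, each $b_i$ lies in $N(D)$ and hence forks with $a$ over $D$. Apply Proposition 5.1 with $m=0$. ∎

**Lemma 6.3.** *For every closed $C$ and every $\sigma\ge s(C)$, there are $n\ge0$ and $\bar b\in N(C)^n$ such that*
$$\delta(a/C)\le\delta(\bar b/C)+(w-n)\sigma. \tag{6.1}$$

*Proof.* If $\delta(b_i/C\bar b_{-i})\le\sigma$, then deleting $b_i$ does not decrease the right side of (6.1). So any tuple satisfying (6.1) can be *trimmed* to one that also satisfies $\delta(b_i/C\bar b_{-i})>\sigma$ for all $i$.

A trimmed tuple has $n\le w$ by Lemma 6.2, so it continues to satisfy (6.1) when $\sigma$ is increased. For each $C$, it is therefore enough to treat $\sigma=s:=s(C)$.

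We use induction on $R_\varphi(a/C)$. If $N(C)$ is empty, then $a$ is the unique $x\in A$ satisfying
$$\forall y\in B\ \bigl(\varphi(x;y)\leftrightarrow d_C(y)\bigr).$$
Hence $\delta(a/C)=0$, and the empty tuple works.

Otherwise, choose $b\in N(C)$ with $\delta(b/Ca)=s$, and put $D=\mathrm{cl}(Cb)$. The types $\mathfrak p_{a/C}$ and $\mathfrak p_{a/D}$ disagree on $\varphi(x;b)$, so $R_\varphi(a/D)<R_\varphi(a/C)$. Also $s(D)\le s$ by Lemma 6.1.

Apply the induction hypothesis to $D$ with $\sigma=s$, and trim. We obtain $\bar c\in N(D)^k$ with
$$\delta(a/D)\le\delta(\bar c/D)+(w-k)s,\qquad \delta(c_i/D\bar c_{-i})>s\quad(i\le k).$$
By Lemma 6.1, every $c_i$ lies in $N(C)$. By (D2),
$$\begin{aligned}\delta(a/C)&=\delta(a/D)+\delta(b/C)-s\\&\le\delta(b\bar c/C)+\bigl(w-(k+1)\bigr)s.\end{aligned}$$
So $b\bar c\in N(C)^{k+1}$ satisfies (6.1). ∎

Finally, apply Lemma 6.3 with $C=C_0$ and $\sigma=1$. Since $\delta(B)=1$, we have $\delta(\bar b/C_0)\le n$, and hence
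$$w+\varepsilon=\delta(a/C_0)\le n+(w-n)=w.$$
This contradiction proves Theorem 1.1. ∎
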